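\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\de}{\partial}
\newcommand{\db}{\overline{\partial}}
\newcommand{\ddbar}{i\partial\overline\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\can}{\omega_{\rm can}}
\newcommand{\WP}{\omega_{\rm WP}}
\newcommand{\SF}{\omega_{\rm SF}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\Gr}{\mathsf{G}}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
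\newtheorem{mtheorem}{Theorem}
\renewcommand{\themtheorem}{\Alph{mtheorem}}
\theoremstyle{definition}
\newtheorem{rk}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{The optimal rate of collapsing for Calabi-Yau metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider the Ricci-flat metrics on a compact Calabi-Yau manifold whose K\"ahler classes shrink the fibers of a holomorphic fibration by a factor $\ve$. Hein and Tosatti proved that they converge smoothly away from the singular fibers, at an unknown rate. We show that the rate is exactly $\ve$, with no hypothesis on the base or on the singular fibers. We identify the coefficient of $\ve$ and bound the remainder by $\ve^{3/2}|\log\ve|^3$ in every local $C^k$ norm. We also expand the metrics to all orders in terms of a single K\"ahler metric on the base. For fibrations over curves and for Lagrangian fibrations of hyperk\"ahler manifolds we compute this metric exactly, and so obtain a complete asymptotic series in $\ve$.
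\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

If the K\"ahler class of a compact Calabi-Yau manifold tends to the pullback of a K\"ahler class from the base of a holomorphic fibration, then the Ricci-flat metrics given by Yau's theorem collapse the fibers. Concluding a line of work that began with Gross and Wilson \cite{GW}, Hein and Tosatti \cite{HT} proved that this collapse is always smooth away from the singular fibers. Their theorem does not say how fast it is. The obstacle is a term in their expansion which is pulled back from the base. This term is sensitive to the singular fibers, so local estimates cannot determine it, and it was shown to vanish in the limit only by compactness. Here we compute it to leading order. The main idea is to give up on describing the metrics near the singular fibers. Instead we estimate their Monge-Amp\`ere energy very precisely, for a whole family of volume forms, and then differentiate with respect to the volume form.

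\subsection{Setup}

Let $X$ be a compact K\"ahler manifold of dimension $N=m+n$ with vanishing real first Chern class, where $m,n>0$. Let $f:X\to B$ be a surjective holomorphic map with connected fibers $X_b$ onto an $m$-dimensional compact K\"ahler space, reduced and irreducible. Let $D\subset B$ consist of the singular points of $B$ and the critical values of $f$, and put $B^\circ=B\setminus D$ and $X^\circ=f^{-1}(B^\circ)$. Pullback by $f$ will be left out of the notation.

Fix a K\"ahler metric $\omega_B$ on $B$ and a Ricci-flat K\"ahler metric $\omega_X$ on $X$, scaled so that $\int_B\omega_B^m=\int_{X_b}\omega_X^n=1$ for $b\in B^\circ$. Let $\mu$ be the probability measure proportional to $\omega_X^N$, and let $\nu=f_*\mu$. For $0<\ve\leq1$ (this is $e^{-t}$ in \cite{HT}) the Ricci-flat metric $\omega_\ve=\omega_B+\ve\omega_X+\ddbar\vp_\ve$ solves
\begin{equation}\label{ma}
\omega_\ve^N=\binom Nn\ve^nv_\ve\,\mu,\qquad v_\ve=1+\kappa\ve+O(\ve^2),
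\end{equation}
where $v_\ve\geq1$ is a polynomial in $\ve$. The limit of $\omega_\ve$ is $\can=\omega_B+\ddbar\vp_0$, where $\vp_0$ is bounded and $\can^m=\nu$ \cite{ST,To}. It is a K\"ahler metric on $B^\circ$, and $\Ric(\can)$ is the Weil-Petersson form $\WP\geq0$. We write $\Delta_{\rm can}=\tr_{\can}\ddbar$.

For $\phi\in C^\infty(X^\circ)$ define, on $B^\circ$,
\[
\theta=\frac{f_*\omega_X^{n+1}}{n+1},\qquad \cE(\phi)(b)=\int_0^1\int_{X_b}\phi\,(\omega_X+\tau\ddbar\phi)^n\,d\tau .
\]
Then $\theta$ is a closed positive $(1,1)$-form with $\kappa=m\int\theta\wedge\omega_B^{m-1}>0$, and
\begin{equation}\label{deligne}
f_*(\omega_X+\ddbar\phi)^{n+1}=(n+1)\bigl(\theta+\ddbar\cE(\phi)\bigr).
\end{equation}
Let $\rho\in C^\infty(X^\circ)$ be the unique function with $\cE(\rho)=0$ such that $\omega_F=\omega_X+\ddbar\rho$ restricts to a Ricci-flat K\"ahler metric on each fiber. Put $\SF=\omega_F-\theta$, so that $f_*\SF^{n+1}=0$. The fiberwise Ricci-flat volume forms are $\mu_b=\omega_F^n|_{X_b}$, and $\mu=\can^m\wedge\omega_F^n$. We write $\underline\phi(b)=\int_{X_b}\phi\,d\mu_b$, and $\Delta_F$ for the fiberwise Laplacian of $\omega_F$.

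If a real $(1,1)$-form $\beta$ is positive on the fibers, its \emph{horizontal part} is $\beta_H(v,\bar v)=\beta(W,\overline W)$, where $W$ is the lift of $v\in T^{1,0}_bB$ that is $\beta$-orthogonal to $X_b$. Then $\beta-\beta_H$ is semipositive of rank $n$, and $f_*\beta^{n+1}=(n+1)\int_{X_b}\beta_H\,\beta^n$.

Finally, $\cO(r(\ve))$ denotes a family of tensors on $X^\circ$ or $B^\circ$ whose $C^k(K)$ norms, for a fixed metric, are at most $C_{k,K}\,r(\ve)$ for every $k$, every compact set $K$ and all small $\ve$.

\subsection{The rate of collapsing}

We will see in Lemma \ref{green} that if $\gamma\in C^\infty_c(B^\circ)$ has $\int\gamma\,d\nu=0$, then there is a unique bounded function $\Gr\gamma$ with $\Delta_{\rm can}\Gr\gamma=\gamma$ and $\int\Gr\gamma\,d\nu=0$. We will also see that the identities
\begin{equation}\label{defu}
\int u\,\gamma\,d\nu=-\int(\Gr\gamma)\,\tr_{\can}\theta\,d\nu
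\end{equation}
determine a function $u\in C^\infty(B^\circ)$ up to a constant, and that $\Delta_{\rm can}u=\kappa-\tr_{\can}\theta$. Thus $\theta_{\rm harm}=\theta+\ddbar u$ is closed and has constant trace $\kappa$. It is the harmonic representative of $\theta$ on the incomplete manifold $(B^\circ,\can)$.

\begin{mtheorem}\label{thmA}
On $X^\circ$ we have
\[
\omega_\ve=\can+\ve\,(\SF+\theta_{\rm harm})+\cO\bigl(\ve^{3/2}|\log\ve|^3\bigr).
\]
In particular, for every $k$ and every compact $K\subset X^\circ$ with nonempty interior, the quantity $\ve^{-1}\|\omega_\ve-\can\|_{C^k(K)}$ has a finite positive limit as $\ve\to0$.
\end{mtheorem}

So the rate $\ve$ is optimal for every fibration. It is optimal for the base component as well, since $\kappa>0$. There is no assumption of projectivity, of equidimensionality, or on the singularities of $B$ or of the fibers. In the notation of \cite[Thm B]{HT}, it follows that the term ${\rm error}_1$ is $O(e^{-t})$ in every $C^k$ norm.

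\subsection{Previous work}

Tosatti \cite{To} proved that $\omega_\ve\to\can$ as currents. Local uniform convergence was proved in \cite{TWY}, and smooth convergence was proved for torus fibers in \cite{GTZ} (with $X$ projective), for isotrivial fibrations in \cite{HT0}, and in general in \cite{HT}. The K\"ahler-Ricci flow analog is in \cite{HLT}. None of these results gives a rate.

Rates were known when the metrics can be constructed by perturbation. This covers fibrations without singular fibers \cite{Fi} (see also \cite{JS}), elliptic $K3$ surfaces \cite{GW,CVZ}, and threefolds with Lefschetz $K3$ fibrations \cite{Li1}. For torus fibers, $\omega_\ve$ is known to be semi-flat to infinite order up to a term from the base \cite[Appendix A]{DJZ}. But even in that case, the recent survey \cite[\S3.3]{To2} records the decay rate of this term as unknown. To our knowledge no rate at all had been proved for general fibrations.

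\subsection{Asymptotics to all orders}

The higher terms are best expressed through the fiber integral
\[
\eta_\ve=\frac{f_*\omega_\ve^{n+1}}{(n+1)\ve^n},
\]
which is a K\"ahler metric on $B^\circ$.

\begin{mtheorem}\label{thmB}
There are recursively computable maps $\Phi_1,\Phi_2,\dots$, independent of $\ve$, from K\"ahler metrics on $B^\circ$ to $C^\infty(X^\circ)$, such that for every $J\geq0$,
\begin{equation}\label{allorders}
\omega_\ve=\eta_\ve+\ve\,\SF+\sum_{j=1}^J\ve^{j+1}\ddbar\Phi_j[\eta_\ve]+\cO(\ve^{J+2}).
\end{equation}
The function $\Phi_j[\eta]|_{X_b}$ depends smoothly on $b$ and on a finite jet of $\eta$ at $b$, and $\Phi_1[\eta]=-\Delta_F^{-1}\tr_\eta(\SF)_H$. Moreover $\eta_\ve=\can+\ve\,\theta_{\rm harm}+\cO(\ve^{3/2}|\log\ve|^3)$.
\end{mtheorem}

The term $\Phi_1[\can]$ is the one found in \cite[Thm B]{HT}, where it is separated from the error only in its fiber components. The expansion \eqref{allorders} controls all components to all orders, and involves no choices. Its proof is short because it takes the smooth convergence of \cite{HT} as input. In two important cases $\eta_\ve$ can be computed exactly.

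\begin{mtheorem}\label{thmC}
Suppose that $m=1$, or that $X$ is an irreducible hyperk\"ahler manifold and $f$ is Lagrangian. Then $\eta_\ve=(1+\kappa\ve/m)\can$ for all $\ve$, and $\omega_\ve$ has a complete asymptotic expansion in integer powers of $\ve$ in $C^\infty_{\rm loc}(X^\circ)$. In the hyperk\"ahler case,
\[
\omega_\ve=(1+\kappa\ve/m)\can+\ve\,\SF+\cO(\ve^J)\quad\text{for every }J.
\]
\end{mtheorem}

For general fibrations with $m\geq2$ we do not determine the $\ve^2$ term of $\eta_\ve$. We neither prove nor disprove that $\eta_\ve$ has a complete expansion, and we do not claim that the remainder in Theorem \ref{thmA} is sharp.

\subsection{Overview of the proofs}

Replace $\mu$ by $(1+s\gamma)\mu$, where $\gamma$ is a test function on $B^\circ$, and let $\cF_\ve(s)$ be the maximal value of the functional whose Euler-Lagrange equation is the resulting Monge-Amp\`ere equation. Then $\cF_\ve'(0)=-\int\vp_\ve\gamma\,d\mu$. Recovering a limit by differentiating an energy is an idea familiar from equidistribution theory, see \cite{BB}.

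We first show that the negative part of $\omega_F$ is bounded by $\WP$ times the logarithm of the distance to $D$. This lets us modify $\can+\ve\omega_F$ into a global positive current which is almost a subsolution. Its potential is within about $\ve$ of the true solution. Since the energy is stationary at the solution, we get an expansion of $\cF_\ve(s)$ with error $O(\ve^2|\log\ve|^3)$.

Next we show that $\cF_\ve$ has four derivatives in $s$ that are bounded independently of $\ve$. A finite difference with step $\sqrt\ve$ then differentiates the expansion at the cost of a factor $\ve^{-1/2}$. This gives Theorem \ref{thmA} in the sense of distributions. The theorem of Hein and Tosatti is used only afterwards, to pass to $C^k$ norms.

\subsection{Organization of the paper}

Section \ref{s:fibers} contains estimates on the fibers as they approach $D$. The barrier is constructed in Section \ref{s:barrier}. In Section \ref{s:energy} we expand and differentiate the energy. Theorems \ref{thmA}, \ref{thmB} and \ref{thmC} are proved in Section \ref{s:main}.

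\section{Estimates on the fibers}\label{s:fibers}

\subsection{Two tools from pluripotential theory}

Let $Y$ be a compact K\"ahler manifold of dimension $k$, and let $\vartheta$ be a closed semipositive $(1,1)$-form with $\int\vartheta^k>0$. Write $\MA(\phi)=(\vartheta+\ddbar\phi)^k/\int\vartheta^k$. We say that an absolutely continuous probability measure $\mu'$ satisfies $S(\alpha,C_0)$, where $0<\alpha\leq1$, if $\int e^{-\alpha(\phi-\sup\phi)}d\mu'\leq C_0$ for all $\vartheta$-psh functions $\phi$. We will use Ko\l odziej's estimate in the following form.

\begin{theorem}[{\cite[Thm A]{DGG}}]\label{dgg}
Suppose that $\mu'$ satisfies $S(\alpha,C_0)$, and let $h$ be a probability density with $\|h\|_{L^2(\mu')}\leq C_0$. Then $\MA(\phi)=h\mu'$ has a bounded $\vartheta$-psh solution, unique up to a constant, and $\osc\phi\leq C(k,C_0)\,\alpha^{-1}$.
\end{theorem}

The next lemma is a variant of a stability argument of Ko\l odziej \cite{Ko}, see also \cite{GLZ}.

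\begin{lemma}\label{comparison}
Suppose that $\mu'$ satisfies $S(\alpha,C_0)$. Let $\vp,\psi$ be $\vartheta$-psh functions of oscillation at most $C_0$. Assume that $\MA(\vp)=\mu'$, and that $\MA(\psi)\geq(1-\delta)\mu'$ outside a Borel set $Z$ with $\mu'(Z)\leq\delta^{2k}$. If $\mu'\{\psi-\vp\leq a\}\geq\frac18$, then
\[
\psi-\vp\leq a+C(k,\alpha,C_0)\,\delta\quad\text{on }Y.
\]
\end{lemma}

\begin{proof}
We may assume that $\delta$ is small. Let $U=\{\psi-\vp>a\}$ and $h=\frac{16}{15}\mathbf 1_U+\delta^{-k}\mathbf 1_Z+c$, where the constant $c\geq0$ makes $h$ a probability density. Then $\|h\|_{L^2(\mu')}\leq4$. By Theorem \ref{dgg} there is a solution of $\MA(\phi)=h\mu'$ with $|\phi-\psi|\leq C$. Fix $L\geq2$ with $L((16/15)^{1/k}-1)\geq2$, and set $\psi'=(1-L\delta)\psi+L\delta\phi$. The mixed Monge-Amp\`ere inequality \cite{Ko,Di} gives
\[
\MA(\psi')\geq\bigl((1-L\delta)(1-\delta)\mathbf 1_{Y\setminus Z}+L\delta h^{1/k}\bigr)^k\mu'\geq(1+\delta)\mu'\quad\text{on }U.
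\]
The set $U'=\{\psi'>\vp+a+CL\delta\}$ is contained in $U$. The comparison principle gives $(1+\delta)\mu'(U')\leq\mu'(U')$, so $\mu'(U')=0$. By the domination principle $U'$ is empty (see \cite[\S2]{BEGZ} for both principles). Since $|\psi'-\psi|\leq CL\delta$, the lemma follows.
\end{proof}

\subsection{A weight function}

In the rest of this section constants are independent of $b\in B^\circ$. Fix a function $0\leq d\leq\frac12$ on $B$ that is locally comparable to $\sum|g_j|$, where the $g_j$ generate the ideal of $D$. The function $H=\omega_B^m\wedge\omega_X^n/\omega_X^N$ is locally comparable to the sum of the squared moduli of the $m\times m$ minors of $df$, and it has no zeros on $X^\circ$. By the Nullstellensatz, $C^{-1}d^{\,C}\leq H\leq C$. Since $\mu$ is a multiple of $H^{-1}\omega_B^m\wedge\omega_X^n$, we get
\begin{equation}\label{poly}
\mu_b\leq Cd^{-C}\omega_X^n|_{X_b},\qquad G:=\log(\nu/\omega_B^m)\geq-C.
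\end{equation}
By the implicit function theorem, near each of its points $X_b$ is a graph of slope at most $1$ over a ball of radius $C^{-1}d^{\,C}$. As $X_b$ is connected and has fixed volume, a chain of at most $Cd^{-C}$ such balls joins any two points. Hence, for all Lipschitz functions $\zeta$,
\begin{equation}\label{cheeger}
\inf_{c\in\mathbb R}\int_{X_b}|\zeta-c|\,\omega_X^n\leq Cd^{-C}\int_{X_b}|\nabla\zeta|_{\omega_X}\,\omega_X^n.
\end{equation}

Let $B'\to B$ be a composition of blowups with centers over $D$, such that $B'$ is smooth and the ideal of $D$ pulls back to the ideal of a divisor $D'$ with simple normal crossing support. We view $B^\circ$ as an open subset of $B'$.

\begin{lemma}\label{weight}
There are $A>0$ and $\lambda\in C^\infty(B^\circ)$ such that $\lambda\geq1+|\log d|$ and
\[
\Theta:=A\omega_B-\ddbar\lambda\geq\theta+\WP\quad\text{on }B^\circ.
\]
\end{lemma}

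\begin{proof}
Call a form $\beta$ on $B^\circ$ \emph{dominated} if $\beta\leq C\omega_B+\ddbar w$ for some $w\in C^\infty(B^\circ)$ that is bounded above. There is an effective divisor $E$ supported in $D'$ such that $\omega_{B'}=C\omega_B+\ddbar\log|s_E|^2$ extends to a K\"ahler form on $B'$. So every smooth form on $B'$ is dominated, and in particular so is $-\ddbar\log|s_{D'}|$.

The mass $\int\theta\wedge\omega_{B'}^{m-1}$ is finite, because it is the integral of a smooth form over the main component of $X\times_BB'$. By the Skoda-El Mir theorem $\theta$ extends to a closed positive current on $B'$. It is therefore a smooth form plus $\ddbar$ of a quasi-psh function, and so it is dominated.

Curvature decreases on complex submanifolds, so $\Ric(\omega_B)\leq C\omega_B$ on $B^\circ$. Hence $\WP=\Ric(\omega_B)-\ddbar G$ is dominated, by \eqref{poly}.

Adding up, $\theta+\WP-\ddbar\log|s_{D'}|\leq A\omega_B+\ddbar w$ with $w$ bounded above. Since $|s_{D'}|$ is comparable to $d$, we can take $\lambda=C-w-\log|s_{D'}|$.
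\end{proof}

The sublevel sets of $\lambda$ are compact in $B^\circ$, and $-\lambda$ extends to an $A\omega_B$-psh function on $B'$ and on $X$. By the H\"ormander-Tian inequality on $X$, $\int e^{\alpha\lambda}d\nu<\infty$ for some $\alpha>0$.

\subsection{A Skoda inequality}

For one-parameter degenerations, estimates of the following kind are due to Li \cite{Li2} in the projective case and to Cao \cite{Ca} in the K\"ahler case. We need one over a base of any dimension, and we prove it without semistable reduction. The use of local branched covers follows \cite{DGG}.

\begin{proposition}\label{skoda}
There are $\alpha,C>0$ such that for all $b\in B^\circ$ and all $\omega_X$-psh functions $\phi$ on $X_b$ with $\sup\phi=0$,
\[
\int_{X_b}e^{-\alpha\phi}\,\omega_X^n\leq Cd(b)^{-C}.
\]
\end{proposition}

\begin{proof}
By regularization we may assume that $\phi$ is smooth. If $\zeta$ is the truncation of $\phi-a$ at $\pm L$, where $a$ is any real number, then
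\begin{equation}\label{trunc}
\int_{X_b}i\de\zeta\wedge\db\zeta\wedge\omega_X^{n-1}=\int_{X_b}\zeta\,\bigl(\omega_X-(\omega_X+\ddbar\phi)\bigr)\wedge\omega_X^{n-1}\leq2L.
\end{equation}

\noindent\emph{Step 1.} We claim that there is a set $\mathcal A\subset\mathbb R$, of uniformly bounded cardinality, such that
\begin{equation}\label{levels}
\int_{X_b}e^{\alpha\dist(\phi,\mathcal A)}\omega_X^n\leq C,\qquad \max\mathcal A\geq-C,\qquad \int_{\{|\phi-a|\leq C\}}\omega_X^n\geq C^{-1}\quad(a\in\mathcal A).
\end{equation}

By Bishop's theorem \cite{Bi}, the closure of the family $\{X_b\}_{b\in B^\circ}$ in the Hausdorff metric is compact and consists of analytic sets of pure dimension $n$. So it is enough to treat the fibers close to one such set $V$. At each point $x\in V$ choose coordinates in which $x$ is isolated in the intersection of $V$ with each coordinate $m$-plane. For each coordinate projection $\pi$ to $\C^n$ there is then a product of balls $P=\Delta\times\Delta''\subset\C^n\times\C^m$, centered at $x$, with $V\cap(\overline\Delta\times\de\Delta'')=\emptyset$. For $X_b$ close to $V$, the map $\pi:X_b\cap P\to\Delta$ is a branched cover, and its degree $q$ is bounded because the volume of $X_b$ is. The Euclidean volume form of an $n$-dimensional complex submanifold is the sum of the pullbacks of Lebesgue measure $dV$ by the coordinate projections. So we obtain finitely many pairs $(P,\pi)$ such that, with $P'=\frac14\Delta\times\Delta''$,
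\begin{equation}\label{wirtinger}
\omega_X^n|_{X_b}\leq C\sum\mathbf 1_{P'}\,\pi^*dV.
\end{equation}

Fix one pair. Let $\phi_1\geq\dots\geq\phi_q$ be the values of $\phi$ on the fibers of $\pi$, counted with multiplicity. These are continuous functions on $\Delta$, locally Lipschitz off the branch locus. Let $a_j$ be a median of $\phi_j$. By \eqref{trunc}, the truncation of $\phi_j-a_j$ at $\pm L$ has Dirichlet energy at most $CL$; the branch locus is removable since it has real codimension two. The Poincar\'e inequality on $\Delta$ gives
\begin{equation}\label{weakL1}
\bigl|\{|\phi_j-a_j|\geq L\}\bigr|\leq C/L.
\end{equation}

Let $p$ be a bounded potential of $\omega_X$ on $P$. Let $S_j$ be the sum of the $j$ largest values of $\phi+p$ on the fibers of $\pi$, minus $a_1+\dots+a_j$, and let $S_0=0$. Off the branch locus $S_j$ is locally a maximum of psh functions, and it is continuous, so it is psh on $\Delta$. By \eqref{weakL1} it is bounded in $L^{1/2}(\Delta)$. The $L^{1/2}$ mean value inequality for subharmonic functions gives $S_j\leq C$ on $\frac34\Delta$. Also $S_j\geq-C$ somewhere in $\frac14\Delta$, by \eqref{weakL1}. The uniform version of Skoda's theorem \cite{Ze} now gives $\int_{\frac14\Delta}e^{-2\alpha S_j}dV\leq C$ for a uniform $\alpha>0$. Since $\phi_j-a_j=S_j-S_{j-1}+O(1)$, we conclude that
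\[
\int_{\frac14\Delta}e^{\alpha|\phi_j-a_j|}dV\leq C,\qquad \phi\leq a_1+C\ \text{ on }X_b\cap P'.
\]
Let $\mathcal A$ consist of all the medians $a_j$ for all pairs $(P,\pi)$. The first two statements in \eqref{levels} follow from this and \eqref{wirtinger}, and the third follows from \eqref{weakL1}.

\medskip\noindent\emph{Step 2.} Suppose that $a-L$ and $a+L$ are consecutive elements of $\mathcal A$, with $L$ large. Let $\zeta$ be the truncation of $\phi-a$ at $\pm1$. By \eqref{levels}, $\zeta$ takes each of the values $\pm1$ on a set of volume at least $C^{-1}$, while $\nabla\zeta$ vanishes outside a set of volume $Ce^{-\alpha L}$. By \eqref{trunc} and Cauchy-Schwarz, $\|\nabla\zeta\|_{L^1}\leq Ce^{-\alpha L/2}$. So \eqref{cheeger} forces $L\leq C|\log d|$. It follows that $\min\mathcal A\geq-C|\log d|$. Hence $-\phi\leq C|\log d|+\dist(\phi,\mathcal A)$, and \eqref{levels} finishes the proof.
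\end{proof}

Suppose that $\mu'\leq Cd^{-C}\omega_X^n$ is a probability measure on $X_b$. Proposition \ref{skoda} and Jensen's inequality show that $\mu'$ satisfies $S(\alpha/\lambda(b),C)$ for $\omega_X|_{X_b}$. With \eqref{poly} and Theorem \ref{dgg} this has three consequences. First, for all $\omega_X$-psh functions $\phi$ on $X_b$,
\begin{equation}\label{L1}
\sup\phi-\int_{X_b}\phi\,\omega_X^n\leq C\lambda,\qquad \sup\phi-\int_{X_b}\phi\,d\mu_b\leq C\lambda.
\end{equation}
Second, the solution of $(\omega_X+\ddbar\phi)^n=\mu'$ has $\osc\phi\leq C\lambda$. Third, since $\cE(\rho)=0$,
\begin{equation}\label{rhobound}
|\rho|\leq C\lambda\quad\text{on }X^\circ.
\end{equation}

\subsection{Positivity of the semi-Ricci-flat form}

We now bound the diameter of the fibers, as was done by Li and Tosatti \cite{LT} for one-parameter polarized families. We then apply an argument of Braun, Choi and Schumacher \cite{BCS}.

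\begin{proposition}\label{positivity}
We have ${\rm diam}(X_b,\omega_F)^2\leq C\lambda(b)$, and $\omega_F+C\lambda\,\WP\geq0$ on $X^\circ$.
\end{proposition}

\begin{proof}
Let $L$ be the diameter, realized by points $x_0,x_1$, and let $\zeta=\max(\dist(x_0,\cdot)-L/4,0)$. By Bishop-Gromov, both balls $B(x_i,L/4)$ have $\mu_b$-measure at least $4^{-2n}$. Approximating the normalized indicator function of the first ball, we find a smooth positive probability density $h\leq C$ with $\int\zeta(1-h)\,d\mu_b\geq C^{-1}L$. Solve $(\omega_F+\ddbar\phi)^n=h\mu_b$. By the remarks above, applied to $\rho+\phi$ and to $\rho$, we have $\osc\phi\leq C\lambda$. Put $\Sigma=\sum_{j=0}^{n-1}\omega_F^j\wedge(\omega_F+\ddbar\phi)^{n-1-j}$. Since $i\de\zeta\wedge\db\zeta\leq C\omega_F$,
\[
C^{-1}L\leq\int_{X_b}i\de\zeta\wedge\db\phi\wedge\Sigma\leq C\Bigl(\int_{X_b}i\de\phi\wedge\db\phi\wedge\Sigma\Bigr)^{1/2}=C\Bigl(\int_{X_b}\phi\,(1-h)\,d\mu_b\Bigr)^{1/2}\leq C\lambda^{1/2}.
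\]

For the second statement fix $v\in T_b^{1,0}B$, with $\omega_F$-orthogonal lift $W$, and let $c=(\omega_F)_H(v,\bar v)$. Schumacher's formula \cite[\S4]{BCS} states that
\begin{equation}\label{schumacher}
\Delta_Fc=\WP(v,\bar v)-|\db W|^2\quad\text{on }X_b,
\end{equation}
where $\db W$ is the harmonic Kodaira-Spencer form of $v$. By \eqref{deligne}, $\underline c=\theta(v,\bar v)\geq0$. The Green function of a Ricci-flat manifold of unit volume and diameter $L$ is at least $-C_nL^2$ \cite[Thm 3.2]{BM}. Hence $c\geq-C\lambda\,\WP(v,\bar v)$, and $\omega_F\geq(\omega_F)_H\geq-C\lambda\,\WP$.
\end{proof}

\section{Construction of a barrier}\label{s:barrier}

\subsection{Perturbing the volume form}

Let $\gamma\in C_c^\infty(B^\circ)$ satisfy $\int\gamma\,d\nu=0$ and $|\gamma|\leq1$. For $|s|\leq\frac12$ set $\mu_s=(1+s\gamma)\mu$ and $\nu_s=(1+s\gamma)\nu$. (The fiber measures will always carry the subscript $b$.) Let $\MA_\ve$ be the normalized Monge-Amp\`ere operator of $\omega_B+\ve\omega_X$ on $X$. Define $\vp_{\ve,s}\in C^\infty(X)$ for $\ve>0$, and a bounded function $\vp_{0,s}$ on $B'$ with supremum zero, by
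\[
\MA_\ve(\vp_{\ve,s})=\mu_s,\qquad T_s^m=\nu_s,\quad\text{where }T_s=\omega_B+\ddbar\vp_{0,s}.
\]
In this section constants are independent of $\ve$, $s$ and $\gamma$.

Every $(\omega_B+\ve\omega_X)$-psh function on $X$ is $C\omega_X$-psh, and so is the pullback of every $\omega_B$-psh function on $B'$. So $\mu_s$ and $\nu_s$ satisfy $S(\alpha,C)$ uniformly, and Theorem \ref{dgg} gives $\osc\vp_{\ve,s}\leq C$ for $0\leq\ve\leq1$. Apply Lemma \ref{comparison} in both directions, with $Z=\emptyset$ and with $a$ a median. This gives
\begin{equation}\label{lipschitz}
\osc(\vp_{\ve,s}-\vp_{\ve,s'})\leq C|s-s'|\qquad(0\leq\ve\leq1).
\end{equation}
By the proof of Lemma \ref{weight}, $-G$ and $\log(\omega_B^m/\omega_{B'}^m)$ are quasi-psh on $B'$. So $\log(\nu_s/\omega_{B'}^m)$ is a difference of quasi-psh functions that are smooth on $B^\circ$. For such densities the solution is smooth on $B^\circ$ \cite[Thm 3]{DL}. Thus $T_s$ is a K\"ahler metric on $B^\circ$, and $T_0=\can$.

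All wedge products below involve currents with bounded potentials. They put no mass on $X\setminus X^\circ$, and their total masses are cohomological.

\subsection{The barrier}

Let $\ve$ be small and write $\ell=|\log\ve|$. Take $R=C_1\ell$, with $C_1$ so large that $Z=\{\lambda\geq R\}$ satisfies $\nu_s(Z)\leq\ve^{2N}$. By \eqref{rhobound} and Proposition \ref{positivity} we can then take $M=C_2\ell$ so that
\[
|\rho|\leq M,\qquad\omega_F+M\Theta\geq0\qquad\text{on }\{\lambda\leq4R\}.
\]
On $\{\lambda<4R\}$ let $\sigma$ be the regularized maximum of $\rho-M\lambda$ and $-2MR$, chosen to equal the ordinary maximum where the two differ by at least $1$. Then $\sigma=\rho-M\lambda$ on $\{\lambda\leq R\}$, and $\sigma=-2MR$ on $\{3R\leq\lambda<4R\}$. So $\sigma$ extends by a constant to a smooth function on $X$, and
\begin{equation}\label{Omega}
|\sigma|\leq C\ell^2,\qquad\Omega:=\omega_X+AM\omega_B+\ddbar\sigma\geq0,\qquad\Omega|_{X_b}=\omega_F|_{X_b}\ \text{ for }b\notin Z.
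\end{equation}
Put $\delta=AM\ve=O(\ve\ell)$, and define the barrier
\[
\psi_s=(1-\delta)\vp_{0,s}+\ve\sigma,\qquad\text{so that}\qquad\omega_B+\ve\omega_X+\ddbar\psi_s=(1-\delta)T_s+\ve\Omega\geq0.
\]
With $c_k=\binom N{n+k}/\binom Nn$ we have
\begin{equation}\label{MApsi}
\MA_\ve(\psi_s)=v_\ve^{-1}\sum_{k=0}^mc_k\,\ve^k(1-\delta)^{m-k}\,T_s^{m-k}\wedge\Omega^{n+k}.
\end{equation}
The measure $T_s^m\wedge\Omega^n$ pushes forward to $\nu_s$, and it equals $\mu_s$ away from $Z$. In particular $\MA_\ve(\psi_s)\geq(1-C\delta)\mu_s$ away from $Z$.

\subsection{Comparison with the solution}

\begin{proposition}\label{twosided}
For a suitable choice of the additive constant in $\vp_{\ve,s}$, we have
\[
-C\ve\ell^2\leq\vp_{\ve,s}-\vp_{0,s}\leq C\ve(\ell^2+\lambda)\quad\text{on }X^\circ.
\]
\end{proposition}

\begin{proof}
Write $\vp=\vp_{\ve,s}$ and $\omega=\omega_B+\ve\omega_X+\ddbar\vp$. On $B^\circ$ define
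\[
\hat\vp=f_*\bigl((\vp-\ve\sigma)\,\Omega^n\bigr)+(n+1)\ve\,\cE(\sigma).
\]
Choose the constant in $\vp$ so that $0$ is a $\nu_s$-median of $\hat\vp-\vp_{0,s}$. Then $\vp$ and $\hat\vp$ are uniformly bounded.

The function $\phi=\vp/\ve$ is $\omega_X$-psh on each fiber. Integration by parts gives $|\int_{X_b}\phi\,(\Omega^n-\omega_X^n)|\leq2n\sup|\sigma|$. Together with \eqref{L1} this yields
\begin{equation}\label{supvshat}
\hat\vp-C\ve\ell^2\leq\sup\nolimits_{X_b}\vp\leq\hat\vp+C\ve(\ell^2+\lambda).
\end{equation}

\noindent\emph{The upper bound.} We show that $\hat\vp$ is almost a subsolution on the base. We have $\ddbar(\vp-\ve\sigma)=\omega-(1-\delta)\omega_B-\ve\Omega$. By \eqref{deligne}, $f_*\Omega^{n+1}=(n+1)(\theta+\ddbar\cE(\sigma)+AM\omega_B)$. Therefore
\begin{equation}\label{push}
(1+n\delta)\omega_B+(n+1)\ve\theta+\ddbar\hat\vp=f_*(\omega\wedge\Omega^n)\geq0.
\end{equation}
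Let $b\notin Z$. Since $\omega\geq\omega_H$, the right-hand side of \eqref{push} is at least $\int_{X_b}\omega_H\,d\mu_b$. Write $\omega^n|_{X_b}=\ve^nh\mu_b$, so that $\int h\,d\mu_b=1$. The Monge-Amp\`ere equation says that $\omega_H^m=v_\ve h^{-1}T_s^m$. By the concavity of $\det^{1/m}$ and Jensen's inequality,
\begin{equation}\label{jensen}
\bigl(f_*(\omega\wedge\Omega^n)\bigr)^m\geq v_\ve\Bigl(\int_{X_b}h^{-1/m}d\mu_b\Bigr)^mT_s^m\geq\nu_s\quad\text{on }B^\circ\setminus Z.
\end{equation}
Now set
\[
\check\vp=\max\Bigl(\frac{\hat\vp-(n+1)\ve\lambda}{1+n\delta+(n+1)A\ve},\,-C_3\Bigr),
\]
with $C_3$ so large that the first entry is the larger one outside $Z$. By \eqref{push} and Lemma \ref{weight}, $\check\vp$ extends to a bounded $\omega_B$-psh function on $B'$. By \eqref{jensen}, $(\omega_B+\ddbar\check\vp)^m\geq(1-C\delta)\nu_s$ outside $Z$. By our normalization, $\check\vp-\vp_{0,s}\leq C\delta$ on a set of $\nu_s$-measure at least $\frac14$. Lemma \ref{comparison} on $B'$ gives $\check\vp\leq\vp_{0,s}+C\delta$ everywhere. Hence $\hat\vp\leq\vp_{0,s}+C\delta+(n+1)\ve\lambda$, and the upper bound follows from \eqref{supvshat}.

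\medskip\noindent\emph{The lower bound.} The points $b\notin Z$ with $\hat\vp(b)\geq\vp_{0,s}(b)$ form a set of $\nu_s$-measure at least $\frac14$. For such $b$, \eqref{supvshat}, \eqref{L1} and Markov's inequality show that $\vp\geq\vp_{0,s}-C\ve\ell^2$ on a subset of $X_b$ of $\mu_b$-measure at least $\frac12$. Since $|\psi_s-\vp_{0,s}|\leq C\ve\ell^2$, we get $\mu_s\{\psi_s-\vp\leq C\ve\ell^2\}\geq\frac18$. Lemma \ref{comparison} on $X$ gives $\psi_s-\vp\leq C\ve\ell^2$ everywhere.
\end{proof}

\begin{rk}
If $B$ is smooth, then $\nu$ has an $L^p$ density with $p>1$ \cite{ST}, so $\vp_0$ is H\"older continuous \cite{Ko2}. The averages of $\lambda$ over balls of radius $r$ in $X$ are $O(|\log r|)$. The sub-mean value inequality for $\vp_\ve$, with $r$ a high power of $\ve$, then turns Proposition \ref{twosided} into the global estimate $\osc_X(\vp_\ve-\vp_0)\leq C\ve|\log\ve|^2$. We will not need this.
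\end{rk}

\section{The first-order expansion of the energy}\label{s:energy}

\subsection{Expansion in $\ve$}

The Monge-Amp\`ere energy $\mathbf E_\ve$ on bounded $(\omega_B+\ve\omega_X)$-psh functions is concave, and it is characterized by $\mathbf E_\ve(0)=0$ and
\begin{equation}\label{cocycle}
\mathbf E_\ve(\phi_1)-\mathbf E_\ve(\phi_0)=\int_0^1\int_X(\phi_1-\phi_0)\,\MA_\ve\bigl((1-\tau)\phi_0+\tau\phi_1\bigr)\,d\tau,
\end{equation}
see \cite{BEGZ}. The functional $I_s(\phi)=\mathbf E_\ve(\phi)-\int\phi\,d\mu_s$ is unchanged by adding constants to $\phi$, and it is maximized by $\vp_{\ve,s}$. Set $\cF_\ve(s)=I_s(\vp_{\ve,s})$. With $T_{s,\tau}=(1-\tau)\can+\tau T_s$, define
\[
\cG(s)=\int_0^1\int_{B^\circ}(\vp_{0,s}-\vp_0)\bigl(m\,\theta\wedge T_{s,\tau}^{m-1}-\kappa\,T_{s,\tau}^m\bigr)\,d\tau-s\int_X\rho\gamma\,d\mu .
\]

\begin{proposition}\label{expansion}
There is a function $\cF_0(s)$, independent of $\ve$, such that
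\[
\cF_\ve(s)-\cF_\ve(0)=\cF_0(s)+\ve\,\cG(s)+O(\ve^2\ell^3),
\]
uniformly in $s$ and $\gamma$.
\end{proposition}

\begin{proof}
\emph{Step 1: replacing the solution by the barrier.} We first claim that
\begin{equation}\label{cln}
\int_X(\ell^2+\lambda)\,T_s^{m-k}\wedge\Omega^{n+k}\leq C\ell^{k+2}\qquad(0\leq k\leq m).
\end{equation}
For $k=0$ this holds because the measure pushes forward to $\nu_s$. For $k\geq1$ the total mass is $O(\ell^k)$, since $\omega_B^{m+1}=0$. To integrate $\lambda$ we use the Chern-Levine-Nirenberg argument. Let $\lambda'=\min(\lambda,r)$, so that $A\omega_B-\ddbar\lambda'\geq0$. If $w$ is a bounded quasi-psh function and $\Sigma$ is a closed positive current of bidimension $(1,1)$, then
\[
\Bigl|\int\lambda'\,\ddbar w\wedge\Sigma\Bigr|=\Bigl|\int w\,\ddbar\lambda'\wedge\Sigma\Bigr|\leq2A\sup|w|\int\omega_B\wedge\Sigma.
\]
So replacing the factors $T_s$ by $\omega_B$, one at a time, changes the integral of $\lambda'$ by $O(\ell^k)$. Then replacing the factors $\Omega$ by $\omega_X+AM\omega_B$ changes it by $O(\ell^2\ell^{k-1})$. The remaining integral is $O(\ell^k)$ because $\lambda\in L^1(X)$. Letting $r\to\infty$ proves \eqref{cln}.

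By \eqref{MApsi},
\[
|\MA_\ve(\psi_s)-\mu_s|\leq C\delta\,T_s^m\wedge\Omega^n+\mathbf 1_Z\,(T_s^m\wedge\Omega^n+\mu_s)+C\sum_{k=1}^m\ve^k\,T_s^{m-k}\wedge\Omega^{n+k}.
\]
By Cauchy-Schwarz, $\int_Z(\ell^2+\lambda)\,d\nu_s\leq C\ell^2\ve^N$. Concavity of $\mathbf E_\ve$, Proposition \ref{twosided} and \eqref{cln} now give
\[
0\leq\cF_\ve(s)-I_s(\psi_s)\leq\int_X(\vp_{\ve,s}-\psi_s)\bigl(\MA_\ve(\psi_s)-\mu_s\bigr)\leq C\ve^2\ell^3.
\]

\noindent\emph{Step 2: replacing the barrier by $\vp_{0,s}$.} The potential $(1-\tau)\vp_{0,s}+\tau\psi_s$ defines the current $(1-\tau\delta)T_s+\ve\Omega_\tau$, where $\Omega_\tau=(1-\tau)\omega_X+\tau\Omega$. As in \eqref{MApsi}, its Monge-Amp\`ere measure differs from $T_s^m\wedge\Omega_\tau^n$ by a signed measure of total variation $O(\ve\ell)$. Also $\psi_s-\vp_{0,s}=\ve\sigma-\delta\vp_{0,s}=O(\ve\ell^2)$. So \eqref{cocycle} gives
\begin{align*}
I_s(\psi_s)-I_s(\vp_{0,s})&=\int_0^1\int_X(\ve\sigma-\delta\vp_{0,s})\bigl(T_s^m\wedge\Omega_\tau^n-\mu_s\bigr)\,d\tau+O(\ve^2\ell^3)\\
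&=\ve\int_{B^\circ}\bigl(\cE(\sigma)-\underline\sigma\bigr)\,d\nu_s+O(\ve^2\ell^3).
\end{align*}
Outside $Z$ we have $\cE(\sigma)-\underline\sigma=\cE(\rho)-\underline\rho=-\underline\rho$. On $Z$ both sides are $O(\ell^2+\lambda)$. Therefore
\begin{equation}\label{step2}
\cF_\ve(s)=I_s(\vp_{0,s})-\ve\int_X\rho\,d\mu_s+O(\ve^2\ell^3).
\end{equation}

\noindent\emph{Step 3: expanding on the base.} The measure $\MA_\ve((1-\tau)\vp_0+\tau\vp_{0,s})$ equals $v_\ve^{-1}\sum_kc_k\ve^k\,T_{s,\tau}^{m-k}\wedge\omega_X^{n+k}$, and $c_1=m/(n+1)$. Its pushforward to the base is
\[
T_{s,\tau}^m+\ve\bigl(m\,\theta\wedge T_{s,\tau}^{m-1}-\kappa\,T_{s,\tau}^m\bigr),
\]
up to total variation $O(\ve^2)$. Subtract \eqref{step2} at $0$ from \eqref{step2} at $s$, and use \eqref{cocycle}.
\end{proof}

\subsection{Regularity in $s$}

For $\ve>0$ the function $\vp_{\ve,s}$, normalized to have $\mu$-mean zero, depends smoothly on $s$ by the implicit function theorem. Since it is a critical point of $I_s$,
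\begin{equation}\label{firstder}
\cF_\ve'(s)=-\int_X\vp_{\ve,s}\,\gamma\,d\mu.
\end{equation}
Put $\|\gamma\|=\sup(|\gamma|+|\de\gamma|_{\omega_B}+|\ddbar\gamma|_{\omega_B})$.

\begin{proposition}\label{four}
If $\|\gamma\|\leq1$, then $|\cF_\ve^{(4)}(s)|\leq C$, with $C$ independent of $\ve$, $s$ and $\gamma$.
\end{proposition}

\begin{proof}
Let $\vp=\vp_{\ve,s}$. Norms and Laplacians refer to $\omega=\omega_B+\ve\omega_X+\ddbar\vp$, and $L^2$ norms to $\mu_s$. We have $\Ric(\omega)=-\ddbar\log(1+s\gamma)\geq-C\omega_B$. So the Chern-Lu inequality gives $\Delta\log\tr_\omega\omega_B\geq-C\tr_\omega\omega_B$, while $\Delta\vp\leq N-\tr_\omega\omega_B$. As in \cite[\S3]{To}, the maximum principle for $\log\tr_\omega\omega_B-(C+1)\vp$ shows that $\omega_B\leq C\omega$. In particular $\Ric(\omega)\geq-C\omega$.

Let $g_j=\de_s^j\vp$. By \eqref{lipschitz}, $|g_1|\leq C$. The function $\Delta g_1=\gamma/(1+s\gamma)$ is bounded and has bounded gradient. By the Bochner formula, $\Delta|\nabla g_1|^2\geq-C|\nabla g_1|^2-C$. The maximum principle for $|\nabla g_1|^2+C'g_1^2$, with $C'$ large, bounds $|\nabla g_1|$. Together with integration by parts this gives
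\begin{equation}\label{gbounds}
\|\nabla g_1\|_{L^\infty}\leq C,\qquad\|\ddbar g_1\|_{L^2}=\|\Delta g_1\|_{L^2}\leq C.
\end{equation}

For $(1,1)$-forms $\beta_i$ write
\[
\langle\beta_1,\dots,\beta_j\rangle=\frac{N!}{(N-j)!}\,\frac{\beta_1\wedge\dots\wedge\beta_j\wedge\omega^{N-j}}{\int_X\omega^N},
\]
and let this be zero if $j>N$. Its absolute value is at most $C|\beta_1|\cdots|\beta_j|\,\mu_s$. Let $\xi_j=\ddbar g_j$. Differentiating $\MA_\ve(\vp)=(1+s\gamma)\mu$ three times gives
\[
\langle\xi_1\rangle=\gamma\mu,\qquad\langle\xi_2\rangle+\langle\xi_1,\xi_1\rangle=0,\qquad\langle\xi_3\rangle+3\langle\xi_2,\xi_1\rangle+\langle\xi_1,\xi_1,\xi_1\rangle=0.
\]
Multiply the second equation by $g_2$ and integrate by parts:
\[
\int\langle i\de g_2\wedge\db g_2\rangle=-\int\langle i\de g_2\wedge\db g_1,\xi_1\rangle.
\]
With \eqref{gbounds} this gives $\|\nabla g_2\|_{L^2}\leq C$. Finally, by \eqref{firstder} and the other two equations,
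\[
\cF_\ve^{(4)}=-\int g_3\langle\xi_1\rangle=-\int g_1\langle\xi_3\rangle=-3\int\langle i\de g_1\wedge\db g_2,\xi_1\rangle-\int\langle i\de g_1\wedge\db g_1,\xi_1,\xi_1\rangle.
\]
The right-hand side is bounded by $C\|\nabla g_1\|_{L^\infty}\|\nabla g_2\|_{L^2}\|\xi_1\|_{L^2}+C\|\nabla g_1\|^2_{L^\infty}\|\xi_1\|_{L^2}^2\leq C$.
\end{proof}

\subsection{The Green operator on the base}

\begin{lemma}\label{green}
Let $\gamma\in C_c^\infty(B^\circ)$ have $\int\gamma\,d\nu=0$. There is a unique bounded function $\Gr\gamma$ on $B^\circ$ with $\Delta_{\rm can}\Gr\gamma=\gamma$ and $\int\Gr\gamma\,d\nu=0$, and $\sup|\Gr\gamma|\leq C\sup|\gamma|$. The identities \eqref{defu} define $u\in C^\infty(B^\circ)$ up to a constant, and $\Delta_{\rm can}u=\kappa-\tr_{\can}\theta$. If $|\gamma|\leq1$, then
\begin{equation}\label{Gprime}
\lim_{s\to0^+}\frac{\cG(s)}s=-\int_X(u+\rho)\,\gamma\,d\mu.
\end{equation}
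\end{lemma}

\begin{proof}
We begin with uniqueness. The function $\lambda'=\min(\lambda,r)$ satisfies
\[
\int i\de\lambda'\wedge\db\lambda'\wedge\can^{m-1}\leq\int\lambda'\,(A\omega_B-\ddbar\lambda')\wedge\can^{m-1}\leq Ar.
\]
So the compactly supported cutoff functions $1-\lambda'/r$ tend to $1$ as $r\to\infty$, and their Dirichlet energies tend to $0$. By the Caccioppoli inequality, bounded harmonic functions on $B^\circ$ are constant.

For existence assume $|\gamma|\leq1$. For $s>0$ let $h_s$ be $(\vp_{0,s}-\vp_0)/s$ minus its $\nu$-mean. By \eqref{lipschitz}, $|h_s|\leq C$. By the arithmetic-geometric mean inequality,
\[
s\,\Delta_{\rm can}h_s=\tr_{\can}T_s-m\geq m(1+s\gamma)^{1/m}-m\geq s\gamma-Cs^2.
\]
Both $\Delta_{\rm can}h_s$ and $\gamma$ have $\nu$-mean zero, so $\|\Delta_{\rm can}h_s-\gamma\|_{L^1(\nu)}\leq Cs$. Hence any sequence $s\to0$ has a subsequence along which $h_s$ converges almost everywhere to a bounded solution, which is $\Gr\gamma$.

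Passing to a further subsequence, the arithmetic and geometric means of the eigenvalues of $T_s$ with respect to $\can$ both tend to $1$ almost everywhere. So $T_s\to\can$ almost everywhere. The positive measures $\theta\wedge T_s^j\wedge\can^{m-1-j}$ have mass $\kappa/m$, and the measures $T_s^j\wedge\can^{m-j}$ have mass $1$. By Scheff\'e's lemma they converge in total variation to $\theta\wedge\can^{m-1}$ and $\nu$ respectively. Therefore
\[
\lim_{s\to0^+}\frac{\cG(s)}s=\int(\Gr\gamma)\,\tr_{\can}\theta\,d\nu-\int_X\rho\gamma\,d\mu.
\]

Since $\tr_{\can}\theta\in L^1(\nu)$, the right-hand side of \eqref{defu} is bounded by $C\sup|\gamma|$. So \eqref{defu} defines a distribution $u$ up to a constant. For $w\in C_c^\infty(B^\circ)$ we have $\Gr\Delta_{\rm can}w=w-\int w\,d\nu$. Taking $\gamma=\Delta_{\rm can}w$ in \eqref{defu} gives $\Delta_{\rm can}u=\kappa-\tr_{\can}\theta$. So $u$ is smooth, and \eqref{Gprime} follows.
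\end{proof}

\subsection{Differentiating the expansion}

\begin{theorem}\label{weak}
For all $\gamma\in C_c^\infty(B^\circ)$ with $\int\gamma\,d\nu=0$ and all small $\ve$,
\[
\Bigl|\int_X\bigl(\vp_\ve-\vp_0-\ve(\rho+u)\bigr)\gamma\,d\mu\Bigr|\leq C\|\gamma\|\,\ve^{3/2}\ell^3.
\]
\end{theorem}

\begin{proof}
Assume $\|\gamma\|\leq1$. For $0<s\leq\frac16$ the finite difference
\[
\mathsf D_sF=\frac{-11F(0)+18F(s)-9F(2s)+2F(3s)}{6s}
\]
equals $F'(0)$ whenever $F$ is a polynomial of degree at most $3$. So \eqref{firstder} and Propositions \ref{expansion} and \ref{four} give
\[
\Bigl|\int_X\vp_\ve\gamma\,d\mu+\mathsf D_s\cF_0+\ve\,\mathsf D_s\cG\Bigr|\leq Cs^3+C\ve^2\ell^3/s.
\]
Letting $\ve\to0$ and using Proposition \ref{twosided}, we get $|\int\vp_0\gamma\,d\mu+\mathsf D_s\cF_0|\leq Cs^3$. Subtracting, we see that $q(\ve)=\ve^{-1}\int(\vp_\ve-\vp_0)\gamma\,d\mu$ satisfies
\[
|q(\ve)+\mathsf D_s\cG|\leq Cs^3/\ve+C\ve\ell^3/s.
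\]
Take $s=\sqrt\ve$. Since $\cG(0)=0$, \eqref{Gprime} shows that $q(\ve)\to\int(u+\rho)\gamma\,d\mu$. Using this same $s$ for both $\ve$ and $\ve/2$ gives $|q(\ve)-q(\ve/2)|\leq C\ve^{1/2}\ell^3$. Summing over the scales $2^{-j}\ve$ proves the theorem.
\end{proof}

\section{Proof of the main theorems}\label{s:main}

We now use the theorem of Hein and Tosatti \cite[Thm A]{HT}: with suitable additive constants, $\vp_\ve\to\vp_0$ in $C^\infty_{\rm loc}(X^\circ)$. We combine it with the following consequence of the interpolation inequalities. Suppose that a family of functions is $\cO(\ve^{-1})$, and is $O(\ve^a)$ locally in $L^1$ or in the dual of $C^2_c$. Then it is $\cO(\ve^{a'})$ for every $a'<a$, which we abbreviate to $\cO(\ve^{a-})$. Interpolation was used to derive decay from higher order bounds in a similar way in \cite{DJZ,JS}, and the formal series below is of the kind constructed in \cite{Fi}.

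\begin{proof}[Proof of Theorem \ref{thmB}, except for its last sentence]
Set
\[
\hat\vp_\ve=\ve\,\cE(\vp_\ve/\ve),\qquad\phi_\ve=\frac{\vp_\ve-\hat\vp_\ve}\ve-\rho,\qquad\varsigma=\SF+\ddbar\phi_\ve.
\]
By \eqref{deligne},
\begin{equation}\label{decomp}
\eta_\ve=\omega_B+\ve\theta+\ddbar\hat\vp_\ve,\qquad\omega_\ve=\eta_\ve+\ve\varsigma,\qquad f_*\varsigma^{n+1}=0,\qquad\cE(\rho+\phi_\ve)=0.
\end{equation}

The function $(\vp_\ve-\underline{\vp_\ve})/\ve$ is $\cO(\ve^{-1})$, and it is locally bounded in $L^1$ by \eqref{L1}. So it is $\cO(\ve^{0-})$. Since $\cE$ is a polynomial expression, it follows that $\hat\vp_\ve=\underline{\vp_\ve}+\cO(\ve^{1-})$ and $\phi_\ve=\cO(\ve^{0-})$. In particular $\eta_\ve\to\can$ locally smoothly.

Dividing \eqref{ma} by $\binom Nn\ve^n\eta_\ve^m\wedge\omega_F^n$ gives
\begin{equation}\label{local}
\frac{\varsigma^n|_{X_b}}{\mu_b}+\sum_{k=1}^m\ve^kQ_k=v_\ve\frac{\can^m}{\eta_\ve^m},\qquad Q_k=c_k\frac{\eta_\ve^{m-k}\wedge\varsigma^{n+k}}{\eta_\ve^m\wedge\omega_F^n}.
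\end{equation}
The right-hand side is constant on the fibers. Subtracting fiber averages, we get
\begin{equation}\label{fibereq}
\frac{(\omega_F+\ddbar\phi_\ve)^n|_{X_b}}{\mu_b}-1=-\sum_{k=1}^m\ve^k\bigl(Q_k-\underline{Q_k}\bigr)=\cO(\ve^{1-}).
\end{equation}
Theorem \ref{dgg} and Lemma \ref{comparison}, applied on the fibers, give $\osc_{X_b}\phi_\ve=O(\ve^{1-})$ locally uniformly in $b$. Since $\cE(\rho+\phi_\ve)=\cE(\rho)$, formula \eqref{cocycle} on the fibers gives
\begin{equation}\label{normal}
\int_0^1\int_{X_b}\phi_\ve\,(\omega_F+\tau\ddbar\phi_\ve)^n\,d\tau=0.
\end{equation}
So $\phi_\ve$ vanishes somewhere on each fiber, and interpolation gives $\phi_\ve=\cO(\ve^{1-})$.

Write the left-hand sides of \eqref{fibereq} and \eqref{normal} as $\Delta_F\phi_\ve+\mathcal N(\phi_\ve)$ and $\underline{\phi_\ve}+\mathcal N'(\phi_\ve)$, where $\mathcal N,\mathcal N'$ are polynomial expressions with no terms of degree less than $2$. Regard $Q_k$ as a function of $(\eta,\phi)$. Then $\phi_\ve=\mathcal P(\ve,\eta_\ve,\phi_\ve)$, where
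\[
\mathcal P(\ve,\eta,\phi)=-\Delta_F^{-1}\Bigl(\mathcal N(\phi)+\sum_{k=1}^m\ve^k\bigl(Q_k-\underline{Q_k}\bigr)\Bigr)-\mathcal N'(\phi).
\]
Here $\Delta_F^{-1}$ acts on functions with zero fiber average, and it is continuous on $C^\infty_{\rm loc}(X^\circ)$.

The map $\mathcal P$ is polynomial in $(\ve,\phi)$, and each of its terms is divisible by $\ve$ or at least quadratic in $\phi$. So $\phi=\mathcal P(\ve,\eta,\phi)$ has a unique formal solution $\sum_{j\geq1}\ve^j\Phi_j[\eta]$. Each coefficient is built from the previous ones by differentiation and by operations along the fibers, so it depends on $\eta$ as stated. At $\phi=0$ we have $Q_1=\tr_\eta(\SF)_H$, which has zero fiber average. This gives the formula for $\Phi_1$.

Let $\phi^J=\sum_{j=1}^J\ve^j\Phi_j[\eta_\ve]$, so that $\phi^J=\mathcal P(\ve,\eta_\ve,\phi^J)+\cO(\ve^{J+1})$. Both $\phi_\ve$ and $\phi^J$ are $\cO(\ve^{1/2})$. If $\phi_\ve-\phi^J=\cO(\ve^a)$, then the structure of $\mathcal P$ gives
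\[
\phi_\ve-\phi^J=\mathcal P(\ve,\eta_\ve,\phi_\ve)-\mathcal P(\ve,\eta_\ve,\phi^J)+\cO(\ve^{J+1})=\cO(\ve^{a+\frac12})+\cO(\ve^{J+1}).
\]
The loss of derivatives is harmless because $\cO$ controls all of them. After finitely many steps we reach $\phi_\ve-\phi^J=\cO(\ve^{J+1})$. With \eqref{decomp} this proves \eqref{allorders}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA} and of the last sentence of Theorem \ref{thmB}]
Fix $\gamma_0\in C_c^\infty(B^\circ)$ with $\int\gamma_0\,d\nu=1$. Let $w$ be $\hat\vp_\ve-\vp_0-\ve u$ plus the constant that makes $\int w\gamma_0\,d\nu=0$. Then $w=\cO(1)$, and by \eqref{decomp},
\[
\eta_\ve=\can+\ve\,\theta_{\rm harm}+\ddbar w.
\]
We have $\hat\vp_\ve=\vp_\ve-\ve\rho-\ve\phi_\ve$ and $\phi_\ve=\cO(\ve)$. So Theorem \ref{weak} shows that $w$ is $O(\ve^{3/2}\ell^3)$ locally in the dual of $C_c^2$. By interpolation, $w=\cO(\ve)$.

Now take the fiber average of \eqref{local}. Since $f_*\varsigma^{n+1}=0$ we have $\underline{Q_1}=0$, so $\eta_\ve^m/\can^m=v_\ve+\cO(\ve^2)=1+\kappa\ve+\cO(\ve^2)$. On the other hand,
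\[
\eta_\ve^m/\can^m=1+\ve\tr_{\can}\theta_{\rm harm}+\Delta_{\rm can}w+\cO(\ve^2),\qquad\tr_{\can}\theta_{\rm harm}=\kappa.
\]
Hence $\Delta_{\rm can}w=\cO(\ve^2)$. Interior elliptic estimates and the weak bound on $w$ give $w=\cO(\ve^{3/2}\ell^3)$. This is the asserted expansion of $\eta_\ve$, and \eqref{allorders} with $J=0$ turns it into the expansion of $\omega_\ve$. The coefficient $\SF+\theta_{\rm harm}$ is positive along the fibers, so it vanishes nowhere. This gives the last statement of Theorem \ref{thmA}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
If $m=1$, then $N=n+1$ and $v_\ve=1+\kappa\ve$. Pushing \eqref{ma} forward gives $\eta_\ve=(1+\kappa\ve)\can$.

In the hyperk\"ahler case let $\varpi$ be the holomorphic symplectic form. For $v\in T_b^{1,0}B$ and any lift $W$ of $v$, the form $\xi_v=(W\lrcorner\,\varpi)|_{X_b}$ is independent of the lift, because $X_b$ is Lagrangian. So $\xi_v$ is a holomorphic $1$-form on $X_b$, independent of $\ve$. The form $\varpi$ is parallel for $\omega_\ve$ and the holonomy is irreducible, so $W\mapsto W\lrcorner\,\varpi$ multiplies squared lengths by a constant $a_\ve$. This map sends $TX_b$ onto the conormal space, and hence sends the orthogonal complement of one onto that of the other. It follows that $|\xi_v|^2_{\omega_\ve}=a_\ve\,(\omega_\ve)_H(v,\bar v)$. Since $\xi_v$ is closed and $\omega_\ve|_{X_b}$ is cohomologous to $\ve\omega_X|_{X_b}$,
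\[
\eta_\ve(v,\bar v)=\frac n{\ve^na_\ve}\int_{X_b}i\xi_v\wedge\overline{\xi_v}\wedge\omega_\ve^{n-1}=\frac n{\ve a_\ve}\int_{X_b}i\xi_v\wedge\overline{\xi_v}\wedge\omega_X^{n-1}.
\]
The last integral is the special K\"ahler metric, whose role as the limit of $\omega_\ve$ was found in \cite{GTZ2}. So all the $\eta_\ve$ are constant multiples of one form, and this form is proportional to $\can=\lim\eta_\ve$. The constant is determined by
\[
\int_{B^\circ}\eta_\ve\wedge\can^{m-1}=\frac1{(n+1)\ve^n}\int_X\omega_\ve^{n+1}\wedge\can^{m-1}=1+\frac{\kappa\ve}m.
\]

In both cases $\Phi_j[\eta_\ve]$ is therefore smooth in $\ve$ up to $\ve=0$. Expanding it in Taylor series in \eqref{allorders} gives the complete asymptotic expansion.

Finally, the smooth fibers of a Lagrangian fibration are tori, and harmonic forms on a flat torus have constant length. By \eqref{schumacher}, $(\omega_F)_H$ is constant on each fiber, hence equal to $\theta$. So $(\SF)_H=0$ and $\SF^{n+1}=0$. All the $Q_k$ then vanish at $\phi=0$, so the formal solution of $\phi=\mathcal P(\ve,\eta,\phi)$ is zero. Thus every $\Phi_j$ vanishes, and \eqref{allorders} gives the last statement.
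\end{proof}

\begin{thebibliography}{BEGZ}

\bibitem[BM]{BM} S. Bando, T. Mabuchi, \emph{Uniqueness of Einstein K\"ahler metrics modulo connected group actions}, Adv. Stud. Pure Math. \textbf{10} (1987), 11--40.

\bibitem[BB]{BB} R. Berman, S. Boucksom, \emph{Growth of balls of holomorphic sections and energy at equilibrium}, Invent. Math. \textbf{181} (2010), 337--394.

\bibitem[Bi]{Bi} E. Bishop, \emph{Conditions for the analyticity of certain sets}, Michigan Math. J. \textbf{11} (1964), 289--304.

\bibitem[BEGZ]{BEGZ} S. Boucksom, P. Eyssidieux, V. Guedj, A. Zeriahi, \emph{Monge-Amp\`ere equations in big cohomology classes}, Acta Math. \textbf{205} (2010), 199--262.

\bibitem[BCS]{BCS} M. Braun, Y.-J. Choi, G. Schumacher, \emph{K\"ahler forms for families of Calabi-Yau manifolds}, arXiv:1702.07886.

\bibitem[Ca]{Ca} J. Cao, \emph{Asymptotics of small eigenvalues on degenerations of K\"ahler manifolds}, arXiv:2605.08023.

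\bibitem[CVZ]{CVZ} G. Chen, J. Viaclovsky, R. Zhang, \emph{Collapsing Ricci-flat metrics on elliptic $K3$ surfaces}, Comm. Anal. Geom. \textbf{28} (2020), 2019--2133.

\bibitem[DJZ]{DJZ} V. Datar, A. Jacob, Y. Zhang, \emph{Adiabatic limits of anti-self-dual connections on collapsed $K3$ surfaces}, arXiv:1809.08583.

\bibitem[DGG]{DGG} E. Di Nezza, V. Guedj, H. Guenancia, \emph{Families of singular K\"ahler-Einstein metrics}, J. Eur. Math. Soc. \textbf{25} (2023), arXiv:2003.08178.

\bibitem[DL]{DL} E. Di Nezza, C.H. Lu, \emph{Complex Monge-Amp\`ere equations on quasi-projective varieties}, J. Reine Angew. Math. \textbf{727} (2017), arXiv:1401.6398.

\bibitem[Di]{Di} S. Dinew, \emph{An inequality for mixed Monge-Amp\`ere measures}, Math. Z. \textbf{262} (2009), 1--15.

\bibitem[Fi]{Fi} J. Fine, \emph{Fibrations with constant scalar curvature K\"ahler metrics and the CM-line bundle}, Math. Res. Lett. \textbf{14} (2007), 239--247.

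\bibitem[GTZ]{GTZ} M. Gross, V. Tosatti, Y. Zhang, \emph{Collapsing of abelian fibered Calabi-Yau manifolds}, Duke Math. J. \textbf{162} (2013), 517--551.

\bibitem[GTZ2]{GTZ2} M. Gross, V. Tosatti, Y. Zhang, \emph{Gromov-Hausdorff collapsing of Calabi-Yau manifolds}, Comm. Anal. Geom. \textbf{24} (2016), 93--113.

\bibitem[GW]{GW} M. Gross, P.M.H. Wilson, \emph{Large complex structure limits of $K3$ surfaces}, J. Differential Geom. \textbf{55} (2000), 475--546.

\bibitem[GLZ]{GLZ} V. Guedj, C.H. Lu, A. Zeriahi, \emph{Stability of solutions to complex Monge-Amp\`ere flows}, Ann. Inst. Fourier \textbf{68} (2018), 2819--2836.

\bibitem[HLT]{HLT} H.-J. Hein, M.-C. Lee, V. Tosatti, \emph{Collapsing immortal K\"ahler-Ricci flows}, arXiv:2405.04208.

\bibitem[HT1]{HT0} H.-J. Hein, V. Tosatti, \emph{Higher-order estimates for collapsing Calabi-Yau metrics}, arXiv:1803.06697.

\bibitem[HT2]{HT} H.-J. Hein, V. Tosatti, \emph{Smooth asymptotics for collapsing Calabi-Yau metrics}, arXiv:2102.03978.

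\bibitem[JS]{JS} W. Jian, Y. Shi, \emph{A ``boundedness implies convergence'' principle and its applications to collapsing estimates in K\"ahler geometry}, arXiv:1904.11261.

\bibitem[Ko1]{Ko} S. Ko\l odziej, \emph{The Monge-Amp\`ere equation on compact K\"ahler manifolds}, Indiana Univ. Math. J. \textbf{52} (2003), 667--686.

\bibitem[Ko2]{Ko2} S. Ko\l odziej, \emph{H\"older continuity of solutions to the complex Monge-Amp\`ere equation with the right-hand side in $L^p$: the case of compact K\"ahler manifolds}, Math. Ann. \textbf{342} (2008), 379--386.

\bibitem[Li1]{Li1} Y. Li, \emph{A gluing construction of collapsing Calabi-Yau metrics on $K3$ fibred $3$-folds}, Geom. Funct. Anal. \textbf{29} (2019), 1002--1047.

\bibitem[Li2]{Li2} Y. Li, \emph{Uniform Skoda integrability and Calabi-Yau degeneration}, arXiv:2006.16961.

\bibitem[LT]{LT} Y. Li, V. Tosatti, \emph{Diameter bounds for degenerating Calabi-Yau metrics}, arXiv:2006.13068.

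\bibitem[ST]{ST} J. Song, G. Tian, \emph{Canonical measures and K\"ahler-Ricci flow}, J. Amer. Math. Soc. \textbf{25} (2012), 303--353.

\bibitem[To1]{To} V. Tosatti, \emph{Adiabatic limits of Ricci-flat K\"ahler metrics}, J. Differential Geom. \textbf{84} (2010), 427--453.

\bibitem[To2]{To2} V. Tosatti, \emph{Ricci-flat metrics on Calabi-Yau manifolds}, arXiv:2509.25607.

\bibitem[TWY]{TWY} V. Tosatti, B. Weinkove, X. Yang, \emph{The K\"ahler-Ricci flow, Ricci-flat metrics and collapsing limits}, Amer. J. Math. \textbf{140} (2018), 653--698.

\bibitem[Ze]{Ze} A. Zeriahi, \emph{Volume and capacity of sublevel sets of a Lelong class of plurisubharmonic functions}, Indiana Univ. Math. J. \textbf{50} (2001), 671--703.

\end{thebibliography}

\end{document}
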